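\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.05in]{geometry}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newcommand{\on}{\operatorname}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\LL}{\mathbb L}
\newcommand{\Sph}{\mathbb S}\newcommand{\OO}{\mathcal O}\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\widehat{\mathbb G}}\newcommand{\N}{\mathcal N}
\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\fa}{\mathfrak a}
\newcommand{\Pri}{\mathbf\Delta}\newcommand{\SN}{\Sph^{\N}}\newcommand{\SD}{\Sph^{\Pri}}
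\newcommand{\Eb}{\overline E}\newcommand{\HT}{\mathrm{HT}}
\newcommand{\MS}{\mathrm{MS}}\newcommand{\MGL}{\mathrm{MGL}}\newcommand{\HH}{\mathrm{HH}}
\newcommand{\SH}{\mathrm{SH}^{\mathrm{syn}}}\newcommand{\Zs}{\Z^{\mathrm{syn}}}
\newcommand{\map}{\on{map}}\newcommand{\iHom}{\underline{\on{Hom}}}
\newcommand{\RHom}{\on{RHom}}\newcommand{\Ext}{\on{Ext}}\newcommand{\Sym}{\on{Sym}}
\newcommand{\Spec}{\on{Spec}}\newcommand{\conn}{\on{conn}}\newcommand{\can}{\mathrm{can}}
\newcommand{\fib}{\on{fib}}\newcommand{\cofib}{\on{cofib}}
\newcommand{\cMod}{\widehat{\on{Mod}}}\newcommand{\Poly}{\mathrm{Poly}}

\title{Formal groups, Hochschild homology, and the prismatic sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift prismatic $F$-gauges to the motivic sphere spectrum. Over any quasisyntomic $\Z_p[\mu_{p^\infty}]$-algebra we construct a stable symmetric monoidal $\infty$-category of the kind proposed by Lurie under the name prismatic stable homotopy theory. Its modules over the integers are prismatic $F$-gauges, and its dual Steenrod algebra has Milnor's basis. Its \'etale realization recovers the $p$-adic stable homotopy type of the generic fiber of a smooth proper scheme. Its Hodge realizations are the filtered Hochschild homologies attached to formal groups. These Hochschild homologies are also the main tool. Together with a computation of natural operations on differential forms, they show that Nygaard-filtered prismatic cohomology is the Hodge completion of $\MGL/(a_1,a_2,\dots)$.
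\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To a one-dimensional formal group $\G$, Moulinos, Robalo and To\"en \cite{MRT} attach a variant $\HH^{\G}$ of Hochschild homology, by mapping out of the classifying stack of the Cartier dual of $\G$. Moulinos \cite{Mou} showed that the degeneration of $\G$ to its Lie algebra gives $\HH^{\G}$ an HKR filtration. He asked whether this filtration has a topological refinement, and observed that the degeneration of $\G_m$ does not itself lift to the sphere spectrum \cite[Section 10]{Mou}.

For $\G_m$ a refinement is known. The HKR filtration is a specialization of the motivic filtration on $\mathrm{TC}^-$, whose graded pieces are Nygaard-filtered prismatic cohomology \cite{BMS2}. To treat all formal groups in this way, one needs prismatic cohomology with coefficients in the sphere. Lurie has conjectured that such a \emph{prismatic stable homotopy theory} exists \cite{LurICM}; see also the introduction of \cite{CF}. It should be to prismatic $F$-gauges what spectra are to complexes of abelian groups.

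In this paper we construct such a theory over bases containing the $p$-power roots of unity. The filtered theories $\HH^{\G}$ are its realizations, and they also make the construction possible.

\subsection{Spectral $F$-gauges}
Let $R=\Z_p[\mu_{p^\infty}]^\wedge_p$, and let $\xi$ generate the kernel of $A_{\inf}(R)\to R$. Quasisyntomic rings with an $R$-algebra structure include $\OO_{\C_p}$ and all smooth algebras over a perfect field of characteristic $p$. We write $\MS_S$ for the non-$\A^1$-invariant motivic spectra of \cite{AHI1,AHI2}, and $D(S^{\mathrm{syn}})$ for prismatic $F$-gauges \cite{Dri,Bha}. A \emph{Milnor monomial} is a monomial in
$$\F_p[x_1,x_2,\dots]\otimes\textstyle\bigwedge(y_1,y_2,\dots).$$
Here $x_m$ and $y_m$ (Milnor's $\xi_m$ and $\tau_m$) have weight $p^m-1$. A monomial has \emph{type} $(w,s)$ if it has weight $w$ and $s$ exterior factors.

\begin{thm}\label{main}
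Let $S$ be a quasisyntomic ring with an $R$-algebra structure. There are a presentably symmetric monoidal stable $\infty$-category $\SH(S)$, a commutative algebra $\Zs$ in it, and an exact symmetric monoidal functor
$$\cH\colon(\MS_S^{\omega})^{\mathrm{op}}\longrightarrow\SH(S),$$
compatible with base change in $S$, with the following properties.
\begin{enumerate}
\item The $\infty$-category of $\Zs$-modules is $D(S^{\mathrm{syn}})$, and $\Zs\otimes-$ is conservative. For a smooth $S$-scheme $X$ of finite presentation, $\Zs\otimes\cH(X)$ is the $F$-gauge of $X$.
\item The module $\Zs/p\otimes\Zs$ is a sum of copies of $\Zs/p\{w\}[2w+s]$, one for each Milnor monomial of type $(w,s)$.
\item Let $S$ be quasiregular semiperfectoid, let $k$ be an $S$-algebra with $p=0$, and let $\G$ be a one-dimensional formal group over $k$ with a coordinate. There is a symmetric monoidal functor $\rho_{\G}$ from $\SH(S)$ to complete filtered $k$-modules which sends $\cH(X)$ to $\HH^{\G}(X_k/k)$ with its HKR filtration.
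\item Let $S=\OO_{\C_p}$, fix an isomorphism $\C_p\cong\C$, and let $X$ be smooth and proper. Inverting $\xi$ in $\cH(X)$ and $p$-completing gives an $E_\infty$-ring $Q(X)$ with a Frobenius endomorphism, and
$$Q(X)\simeq C^*\bigl(X(\C);\Sph_{W(\C_p^\flat)}\bigr)$$
naturally and equivariantly. In particular $Q(X)^{\varphi=1}$ is the $p$-completed Spanier--Whitehead dual of $X(\C)_+$.
\end{enumerate}
\end{thm}

Here $\Sph_{W(\C_p^\flat)}$ is the ring of spherical Witt vectors, and $Q(X)$ is defined in Section~\ref{etale}. Part (iv) extends the \'etale comparison theorem of \cite{BMS1} from ordinary cohomology to stable cohomotopy.

\subsection{The prismatic sphere}
Let $E$ and $\Pri$ be the motivic $E_\infty$-rings over $R$ that represent Nygaard-filtered and unfiltered prismatic cohomology. The coefficient ring of $E$ is $A_{\inf}[u,t]/(ut-\xi)$. Let $\Lambda=\MGL/(a_1,a_2,\dots)$ be the quotient of algebraic cobordism by generators of the Lazard ring.

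\begin{thm}\label{sphere}
There is a map of $E_\infty$-rings $\SN\to E$ in $\MS_R$ which induces an equivalence $\SN\otimes\Lambda\simeq E$. The classes $u$ and $t$ lift uniquely to $\SN$. If $\SD=\SN[t^{-1}]$, there is a unique $E_\infty$-map $\varphi\colon\SN[u^{-1}]\to\SD$, and it lifts the Frobenius $E\to\Pri$.
\end{thm}

We obtain $\SN$ by localizing the motivic sphere with respect to Hodge cohomology. This works because of a prismatic form of the Hopkins--Morel theorem.

\begin{thm}\label{HM}
The map $\Lambda\to E$ induces an equivalence on Hodge cohomology with coefficients in any $R/p$-module.
\end{thm}

The proof compares a lower and an upper bound for the Hodge cohomology of $E$. The lower bound comes from $\HH^{\G}$: we show that it is an oriented cohomology theory with formal group $\G$, so that isomorphisms of formal groups produce Steenrod operations. The upper bound rests on the following computation, in which $\Ext$ groups are taken between functors on polynomial $\F_p$-algebras.

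\begin{thm}\label{ext}
For a finite strict polynomial functor $P$ of degree $b\ge1$ over $\F_p$,
$$\RHom_\OO(P(\Omega^1),\OO)\simeq P(\F_p)^\vee[-2b].$$
In particular $\Ext^*_\OO(\Omega^b,\OO)=0$ for $b\geq 2$. The group $\Ext^*_\OO(\Omega^1,\OO)$ is spanned by the extension class of $\tau^{\le1}F_*\Omega^\bullet$.
\end{thm}

\subsection{Earlier work}
Carmeli and Feng \cite{CF}, following ideas of Lurie, construct an approximation to the prismatic stable homotopy category in characteristic $p$ by perfectoid nearby cycles. They and Annala--Elmanto \cite{AE} obtain Steenrod operations on syntomic cohomology in this way.

Bachmann and Hopkins \cite{BH} recently proved the Hopkins--Morel isomorphism at the characteristic, removing an obstacle identified by Lurie. Their theorem concerns the $\A^1$-invariant category. It does not compute maps to Hodge cohomology, which is not $\A^1$-invariant, and we do not use it. The cotangent complex of a divided power algebra accounts for the Milnor basis both in their argument and in ours.

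The strategy of comparing $\Lambda$ with its target through the Steenrod algebra is that of Hopkins, Morel and Hoyois \cite{Hoy}. Mundinger \cite{Mun} used deformations of the filtered circle to produce operations on Hodge cohomology. Our weight argument in Lemma~\ref{weights} goes back to Breen \cite{Bre}, and the test stacks $\mathrm B\mu_p$ and $\mathrm B\alpha_p$ are those of \cite{ABM}.

\subsection{Scope}
We do not treat bases without $p$-power roots of unity, such as $\Z_p$. We claim only the properties listed in Theorem~\ref{main}, and not every property that Lurie predicts. We also do not compare our theory with that of \cite{CF}, or with the spectra $\mathrm{THH}^{\G}$ of \cite{Mou}.

\subsubsection*{Outline}
Section~\ref{basic} collects background. Section~\ref{hoch} orients $\HH^{\G}$, and Section~\ref{forms} proves Theorem~\ref{ext}. Sections~\ref{secsphere} and~\ref{frob} prove Theorems~\ref{HM} and~\ref{sphere}. Sections~\ref{gauges} and~\ref{real} prove Theorem~\ref{main}.

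\subsubsection*{Conventions}
Tensor products, quotients and symmetric powers are derived. We use derived commutative rings in the sense of \cite{BM,Rak}. We write $\map$ for mapping spectra and $\iHom$ for internal mapping objects. A subscript on a graded complex denotes a weight component. We put $\bar R=R/p$, a local ring with residue field $\F_p$.

\section{Basic notions from motivic homotopy theory}\label{basic}

\subsection{Motivic spectra}
Let $\mathcal C$ be the $\infty$-category of Nisnevich sheaves of spectra on finitely presented smooth $R$-schemes that satisfy smooth blowup excision. Then $\MS=\MS_R$ is obtained from $\mathcal C$ by inverting $T=(\PP^1,\infty)$. The \emph{levels} of $M\in\MS$ are the sheaves $M_n(U)=\map(U_+,T^nM)$. They detect equivalences and preserve limits and colimits.

We use the following construction from \cite[Section 6]{AHI2} and \cite[Section 3]{AP}. Let $A_*$ be a graded commutative algebra of sheaves with a first Chern class satisfying the projective bundle formula. There is a symmetric monoidal left adjoint from $\MS$ to the graded $A_*$-modules satisfying that formula, and it sends $T$ to the shift of grading. Its right adjoint does not change levels. In particular $A_*$ defines an oriented $E_\infty$-ring $A$ in $\MS$.

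\begin{lem}\label{tel}
For $M,N\in\MS$ we have $\map(M,N)\simeq\lim_n\map(M_n,N_n)$.
\end{lem}

\begin{proof}
Let $\mathcal U$ be the $\infty$-category of symmetric sequences of spectra, which acts on $\mathcal C$ through $T$. By \cite{Rob}, $\MS=\mathcal C\otimes_{\mathcal U}\on{Fun}(QS^0,\mathrm{Sp})$. The telescope of $T\otimes-$ on $\mathcal C$ is $\mathcal C\otimes_{\mathcal U}\on{Fun}(\Z\times B\Sigma_\infty,\mathrm{Sp})$. The map $\Z\times B\Sigma_\infty\to QS^0$ is acyclic, so left Kan extension along it is a Verdier quotient. Verdier quotients are cofibers of presentable stable $\infty$-categories, so they are preserved by $\mathcal C\otimes_{\mathcal U}-$. Hence $M\mapsto(M_n)_n$ is fully faithful into the telescope.
\end{proof}

We write $\conn M\ge m$ if $M_n(U)$ is $(2n+m-d-1)$-connective for all $n$ and all affine $U$ of relative dimension $d$. This condition is stable under colimits and extensions. The functor $\Sigma^sT^w$ raises it by $s+2w$, which we call the \emph{dimension} of $\Sigma^sT^w$.

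\subsection{Algebraic cobordism}
By \cite{AHI1}, $\MGL$ is an $E_\infty$-ring and is the initial oriented homotopy commutative ring. For oriented $A$ we have $A\otimes\MGL=A[b_1,b_2,\dots]$.

Call a dualizable object $Y$ \emph{pure} if $\MGL\otimes Y$ is a finite sum of modules $T^w\MGL$, and \emph{effective} if moreover all $w\ge0$. The Grassmannian model of $\MGL$ \cite{AHI1} and Atiyah duality \cite{AHI2} present $\MGL$ as a filtered colimit of effective pure objects.

Choose elements $a_i$ of weight $i$ in the Lazard ring $\mathbf L$ that are $p$-local polynomial generators. We take $a_{p^m-1}$ to be the coefficient of $x^{p^m}$ in the $p$-series. Let $\Lambda$ be the tensor product over $\MGL$ of the modules $\MGL/a_i$. Put
$$J=\fib(\one\to\Lambda),\qquad\Lambda^{(m)}=\cofib(J^{\otimes m}\to\one).$$
The tower $(\Lambda^{(m)})$ has layers $\Lambda\otimes J^{\otimes j}$.

\begin{lem}\label{cells}
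Let $A$ be an oriented $E_\infty$-ring.
\begin{enumerate}
\item $A\otimes\Lambda$ is obtained from $A$ by attaching cells $\Sigma^sT^wA$ with $s\ge0$ and $w\ge1$, finitely many for each $w$. Thus $A\otimes J^{\otimes j}$ has cells of dimension at least $j$, finitely many in each dimension.
\item If $A_{-w}(R)$ lies in degrees $\le-2$ for all $w\ge1$, the unit extends to a map $\Lambda\to A$, unique up to homotopy.
\item If $p=0$ in $A$ and the formal group law is additive, then $A\otimes\Lambda$ is a sum of modules $\Sigma^sT^wA$, one for each Milnor monomial of type $(w,s)$.
\item If $A_n(R)$ is discrete for all $n\le0$, the orientation refines uniquely to an $E_\infty$-map $\MGL\to A$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $A\otimes\Lambda=A[b_1,b_2,\dots]/(a_1,a_2,\dots)$, and (ii) follows from (i).

For (iii), the map from $\mathbf L$ factors through $\F_p[b_1,b_2,\dots]$. There $a_{p^m-1}$ maps to zero, and every other $a_i$ maps to a nonzero multiple of $b_i$ modulo decomposables. Dividing by the latter elements leaves the polynomial generators $x_m=b_{p^m-1}$. Dividing by the former adjoins the exterior generators $y_m$.

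For (iv), $\map(\MGL^{\otimes r},A)$ is a product of spectra $A_{-w}(R)$, hence is discrete. The monadic resolution of $\MGL$ then identifies the space of $E_\infty$-maps with the set of homotopy ring maps.
\end{proof}

\subsection{Prismatic cohomology}
For $U$ smooth over $R$, with $p$-adic completion $\widehat U$, put
$$E_n(U)=R\Gamma(\widehat U,\N^{\ge n}\Pri\{n\})[2n],\qquad \Pri_n(U)=R\Gamma(\widehat U,\Pri\{n\})[2n].$$
These define oriented $E_\infty$-rings with maps $\can,\varphi\colon E\to\Pri$, whose equalizer $Z$ is syntomic cohomology. For an $\bar R$-module $M$, let $H_M$ be the motivic spectrum with levels $R\Gamma(U,\Omega^n_{U/R}\otimes_RM)[n]$. We write $H=H_{\bar R}$. We use the following facts from \cite{BMS2,BS,BL}; see \cite[Section 6]{AHI2} for representability.

\begin{enumerate}[label={\rm(P\arabic*)}]
\item $E_n(R)$ is concentrated in degree $2n$, and these groups form the ring $A_{\inf}[u,t]/(ut-\xi)$, with $u$ in level $1$ and $t$ in level $-1$. Moreover $\conn E\ge0$.
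\item The map $\can$ identifies $\Pri$ with $E[t^{-1}]$. The map $\varphi$ is the Frobenius on $A_{\inf}$, and it identifies $\Pri$ with the $(p,\xi)$-completion of $E[u^{-1}]$.
\item $E$ is $(p,t)$-complete. The quotient $\Eb=E/t$ is an $E_\infty$-algebra over $E$ with levels $\N^n[2n]$. On affines, $\N^n$ is the truncation $\tau^{\le n}$ of Hodge--Tate cohomology, and $u$ is the inclusion of truncations. There is a ring map $\Eb\to H$, and it identifies $H$ with $\Eb/(u,p)$.
\item The functors $\N^n$ and $\cQ_n=(\Pri/\N^{\ge n})\{n\}$ extend to all animated rings and commute with sifted colimits after $p$-completion. On polynomial $\F_p$-algebras, $\N^n=\tau^{\le n}F_*\Omega^\bullet$. There the natural map $\cQ_n\to\Omega^{<n}$ induces the Cartier maps $\N^a\to\Omega^a[-a]$ on graded pieces.
\item A compatible system $\epsilon$ of $p$-power roots of unity gives, through $c_1$, a Bott element $\beta\in\pi_2E_1(R)$. It is a unit multiple of $([\epsilon^{1/p}]-1)u$.
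\end{enumerate}

Lemma~\ref{cells}(ii) provides a map $\Lambda\to Z$. We compose it with the maps to $E$, $\Pri$ and $H$.

\begin{lem}\label{bott}
We have $\Pri[1/\xi]\otimes\Eb/p=0$.
\end{lem}

\begin{proof}
Call this ring $A$. A primitive $p$th root of unity defines a line bundle $\mathcal L$ on the constant presheaf $S^1\cup_pe^2$. In either tensor factor, $c_1(\mathcal L)$ is the collapse onto the top cell followed by $\beta$, so its square is zero. The two orientations of $A$ agree modulo squares, so the two classes $c_1(\mathcal L)$ agree. As $p=0$ in $A$, the two images of $\beta$ are equal. By (P4), the first is invertible and the second is nilpotent.
\end{proof}

\section{$\G$-Hochschild homology as an oriented theory}\label{hoch}

\begin{const}
Let $k=\bigoplus_{w\ge0}k_w$ be a graded $\F_p$-algebra. Let $F$ be a formal group law over $k$, homogeneous for variables of weight $-1$, with formal group $\G$. The graded derived ring
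$$C_F=R\Gamma(\mathrm B\G^\vee,\OO)$$
has underlying module $\RHom_{k[[x]]}(k,k)$. This is free on $1$ and on a class of degree $-1$ and weight $1$. Therefore $-\otimes_kC_F$ has a left adjoint on graded derived $k$-algebras.

For a $k_0$-algebra $A$, let $\HH^F(A)$ be the value of this adjoint on $A\otimes_{k_0}k$, and let $\HH^F_n(A)$ be its part of weight $-n$. Thus $\HH^F(A)$ is the ring of functions on $\on{Map}(\mathrm B\G^\vee,\Spec A)$. It is an $A$-algebra, it commutes with base change in $k$, and it is functorial for isomorphisms of formal groups.
\end{const}

Given an ungraded law $F$ over $k_0$, the law $F_\lambda=\lambda^{-1}F(\lambda x,\lambda y)$ over $k_0[\lambda]$ is its deformation to the normal cone. In this case $\HH^{F_\lambda}_*$ is the filtered $\G$-Hochschild homology of \cite[Theorem 7.3]{Mou}.

\begin{prop}\label{orient}
Let $A$ range over smooth $k_0$-algebras.
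\begin{enumerate}
\item $\HH^F_n(A)$ has a natural complete filtration with layers $\Omega^{n+w}_{A/k_0}[n+w]\otimes_{k_0}k_w$ for $w\ge0$.
\item There is a first Chern class in $\HH^F_1$ that lifts the Hodge class and has formal group law $F$. A strict isomorphism $g\colon F\to F'$ identifies $c_1^{F'}$ with $g(c_1^F)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) After base change to $k_0$, the ring $C_F$ lives in weights $0$ and $1$, so it is a trivial square-zero extension. Hence $\HH^F(A)\otimes_kk_0=\Sym_A(\Omega^1_{A/k_0}[1])$. Filtering $k$ by the ideals $k_{\ge w}$ gives the stated layers.

For polynomial $A$, the ring $\HH^F(A)$ is free on copies of $C_F^\vee$, so $\HH^F_n(A)$ is $n$-connective. The same follows for all $A$ by sifted colimits. Thus the $w$th step of the filtration is $(n+w)$-connective, and the filtration is complete.

(ii) Let $Y=\Spec\HH^F(A)$. Pull a line bundle $\mathcal L$ back along the evaluation map $\mathrm B\G^\vee\times Y\to\Spec A$. Then $\G^\vee$ acts on it through a character
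$$\chi(\mathcal L)=\textstyle\sum_n\chi_ne_n\in\OO(\G^\vee)\otimes_k\HH^F(A),$$
where $(e_n)$ is the basis dual to the powers of the coordinate. This is natural in $(A,\mathcal L)$, so it globalizes. Put $c_1(\mathcal L)=\chi_1$.

A character is group-like, so $\chi_n=c_1^n$. The identity $\chi(\mathcal L\otimes\mathcal L')=\chi(\mathcal L)\chi(\mathcal L')$ now says that the formal group law is $F$. The statement about $g$ holds because $\chi$ does not depend on the coordinate. Over $k_0$, an automorphism $f\in A^\times$ of the trivial bundle is sent to $df/f$. Hence $c_1$ lifts the Hodge class.
\end{proof}

Descent and the projective bundle formula follow from the case of Hodge cohomology. So if $k_0$ is an $\bar R$-algebra, the sheaves $U\mapsto\HH^F_n(U_{k_0})$ define an oriented $E_\infty$-ring $h^F\in\MS$. By Lemma~\ref{cells}(iv), it is uniquely an $E_\infty$-algebra over $\MGL$.

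\begin{prop}\label{factor}
The map $\Lambda\to H\otimes\Lambda$ factors through $\Lambda\to H$.
\end{prop}

\begin{proof}
Let $F$ be the universal law over $\bar R\otimes\mathbf L$. By Proposition~\ref{orient}(ii), the class $a_i$ in $\MGL$ acts on $h^F$ as the scalar $a_i$. Dividing by these scalars one at a time and using base change gives $h^F\otimes_{\MGL}\Lambda\simeq H$.

Let $F'$ be the law over $\bar R[b_1,b_2,\dots]$ with exponential $x+\sum b_ix^{i+1}$. It is isomorphic to the additive law. Hence $h^{F'}\simeq H[b_1,b_2,\dots]$, with orientation $c_1+\sum b_ic_1^{i+1}$. In other words, $H\otimes\MGL\to h^{F'}$ is an equivalence of $\MGL$-algebras. Now apply $-\otimes_{\MGL}\Lambda$ to the base change map $h^F\to h^{F'}$.
\end{proof}

We need two individual operations as well. The Hodge cohomology of $\mathrm B\mu_p$ over $\F_p$ is $\bigwedge(\sigma)\otimes\F_p[c]$, where $\sigma\in H^0(\Omega^1)$ and $c\in H^1(\Omega^1)$ is the Chern class of the tautological bundle. Its Hodge spectral sequence degenerates \cite{Tot,ABM}.

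\begin{lem}\label{ops}
Let $j=p^m$ with $m\ge1$. On smooth $\F_p$-algebras there are natural $\OO$-linear maps
$$\Omega^1[1]\to\Omega^j[j]\qquad\text{and}\qquad\Omega^1[1]\to\Omega^j[j+1],$$
which send $c$ and $\sigma$, respectively, to nonzero multiples of $c^j$.
\end{lem}

\begin{proof}
The automorphism $x\mapsto x+bx^j$ of the additive law over $\F_p[b]$ acts on its Hochschild homology. By Proposition~\ref{orient}(ii), the coefficient of $b$ is the first map.

For the second, take the Honda law $F$ over $\F_p[v]$, with $[p](x)=vx^j$. We have a cofiber sequence $\HH^F_j\xrightarrow{v}\HH^F_1\to\Omega^1[1]$. On $\mathrm B\mu_p$ we have $vc_1^j=[p](c_1)=0$. So $c_1^j$ is the boundary of a class in $H^0(\Omega^1)=\F_p\sigma$. Compose the boundary map with $\HH^F_j\to\Omega^j[j]$.
\end{proof}

\section{Natural operations on differential forms}\label{forms}

Let $\Poly$ be the category of finitely generated polynomial $\F_p$-algebras. In this section a \emph{presheaf} is a functor $\Poly\to\mathrm{Sp}$, which we extend to animated rings by left Kan extension. We write $\RHom$ for maps of presheaves and $\RHom_\OO$ for maps of $\OO$-modules. Degrees of $\Ext$ classes are cohomological.

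\subsection{Finiteness and weights}
A presheaf is \emph{pseudo-coherent} if it has a bounded below cell structure with finitely many cells $\Sigma^i\Sph[\A^n]$ for each $i$. For $\OO$-modules we use the cells $\Sigma^i\OO[\A^n]$. For such $\cF$ and a discrete target, $\RHom(\cF,-)$ commutes with tensoring by a vector space. Moreover $\RHom_\OO(-,\OO)$ preserves tensor products of pseudo-coherent modules, as one checks on cells.

The maps $\Sigma^{-r}\Sigma^\infty K(\mathbb G_a,r)\to\OO$ are increasingly connected, and $K(\mathbb G_a,r)$ is a simplicial affine space. So $\OO$ is a pseudo-coherent presheaf, and hence so is every pseudo-coherent $\OO$-module.

\begin{lem}
For every finite strict polynomial functor $P$, the $\OO$-module $P(\Omega^1)$ is pseudo-coherent.
\end{lem}

\begin{proof}
The categories of $\F_p$-linear representations of finite sets, and of finite $\F_p$-vector spaces, are locally noetherian \cite{SS}. The first fact resolves the functor $Y\mapsto P(\F_p[Y])$ by finite sums of functors $\F_p[Y^m]$. Thus $P$ takes finite sums of modules $\OO[\A^n]$ to pseudo-coherent modules. The second fact shows that $A\mapsto A^{\otimes r}$ is a pseudo-coherent $\OO$-module, and hence so is ordinary Hochschild homology $\HH$.

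Call a module \emph{$n$-finite} if it has a cell structure with finitely many cells of dimension $\le n$. The module $\Omega^1$ is $0$-finite. Suppose it is $n$-finite. Applying $P$ to a simplicial resolution shows that every $P(\Omega^1)$ is $n$-finite. By the HKR theorem, $\tau_{\ge2}\HH$ is then $(n+2)$-finite. Hence $\Omega^1[1]=\cofib(\tau_{\ge2}\HH\to\tau_{\ge1}\HH)$ is $(n+3)$-finite. The lemma follows by induction.
\end{proof}

An action of the multiplicative monoid $\A^1$ on a pseudo-coherent presheaf $\cF$ makes $\Ext^*(\cF,\OO)$ a comodule over $\OO(\A^1)$, that is, a graded vector space.

\begin{lem}\label{weights}
Let $\cF$ be a pseudo-coherent $\OO$-module on which $\lambda\in\A^1$ acts by $\lambda^m$. Let $j\ge1$ be prime to $p$. The weight $j$ part of $\Ext^*(\cF,\OO)$ is $\Ext_\OO^*(\cF,\OO)$ if $m=j$, and is zero otherwise.
\end{lem}

\begin{proof}
We reduce to the cells $\OO[\A^n]$, and then to $\cF=\OO$. The cohomology of $K(\mathbb G_a,r)$ is $\Sym(\F_p[-r])$, and $\Sym^i$ has weight $mi$. If $i\geq1$ is not a power of $p$, some binomial coefficient $\binom ia$ with $0<a<i$ is a unit. Then $\Sym^i$ is a retract of $\Sym^a\otimes\Sym^{i-a}$. It lies in degrees $\ge2r$ and contributes nothing stably. So weight $j$ arises only from $i=1$ and $m=j$, and this contributes $\F_p=\Ext_\OO^*(\OO,\OO)$.
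\end{proof}

\subsection{Maps into forms of positive degree}
For a finite-dimensional vector space $V$, let $D_V=\F_p\oplus V$ be the square-zero extension, with $V$ in weight $1$. Ring maps $\Sym_A(\Omega_A^1\otimes V^\vee)\to B$ correspond to ring maps $A\to B\otimes D_V$. Put $\cF^V(B)=\cF(B\otimes D_V)$. By adjunction,
\begin{align}
\RHom(\cF,\Sym(\Omega^1\otimes V^\vee))&\simeq\RHom(\cF^V,\OO),\label{adj1}\\
\RHom_\OO(\cF,\Sym(\Omega^1\otimes V^\vee))&\simeq\RHom_\OO(\cF^V\otimes_{\OO\otimes D_V}\OO,\OO).\label{adj2}
\end{align}
The functor $\cF\mapsto\cF^V$ preserves representable presheaves, and hence pseudo-coherence. The monoid $\A^1$ acts on $\cF^V$ by scaling $V$, and weight $j$ on the right corresponds to $\Sym^j$ on the left.

To pass from symmetric powers to forms, let $C_a=\F_p\oplus\F_p[-1]$ be the ring $C_F$ of the additive law. Let $\Phi(D)$ be one of $\LL_D\otimes_D\F_p$, $L\Omega^a_D$ or $L\Omega^{<n}_D$. The functor $V\mapsto\Phi(D_V)_i$ is built by finitely many extensions from composites of symmetric powers of total degree $i$, so it is $i$-excisive \cite{BM}. Now $\F_p[-1]$ is the initial vertex of the strongly cocartesian cube $K\mapsto\fib(\F_p[K]\to\F_p)$, for $K\subseteq\{0,\dots,j\}$, whose other vertices are vector spaces. Also $\Sym^j(\Omega^1[1])=\Omega^j[j]$. We obtain the following rule, for $i\le j$ and for either kind of $\RHom$.
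\begin{equation}\label{rule}
\begin{gathered}
\text{If }\RHom(\cF,\Sym^j(\Omega^1\otimes V^\vee))\simeq\Phi(D_V)_i^\vee\text{ naturally in }V,\\
\text{then }\RHom(\cF,\Omega^j[j])\simeq\Phi(C_a)_i^\vee.
\end{gathered}
\end{equation}

\begin{lem}\label{cot}
The complex $\fa=\LL_{C_a}\otimes_{C_a}\F_p[1]$ has a basis of classes $x_m$ $(m\ge0)$ in homological degree $0$ and $y_m$ $(m\ge1)$ in homological degree $1$, both of weight $p^m$. Moreover $\LL_{C_a}[1]\simeq C_a\otimes\fa$.
\end{lem}

\begin{proof}
The complex $\fa$ is the cotangent complex at the origin of
$$\F_p\otimes_{C_a}\F_p=\OO(\G_a^\vee)=\F_p[x_0,x_1,\dots]/(x_0^p,x_1^p,\dots).$$
The relations give the classes $y_m$. The cotangent complex of $C_a$ is free because $C_a$ is a cogroup in derived rings, $\mathrm B\G_a^\vee$ being a group stack.
\end{proof}

\subsection{Maps into the structure sheaf}
Put $\Xi(P)=\RHom_\OO(P(\Omega^1),\OO)$. Let $I^{(n)}$ be the $n$th Frobenius twist functor, and put
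$$\Xi_n=\Xi(I^{(n)})=\RHom_\OO(\Omega^1,F^n_*\OO).$$

\begin{prop}\label{twist}
The complex $\Xi_n$ is one-dimensional and lies in degree $2p^n$.
\end{prop}

\begin{proof}
Apply \eqref{adj2} to $F^{n*}\Omega^1$. The module $\LL_{B\otimes D_V}\otimes_{B\otimes D_V}B$ is an extension of $B\otimes(\LL_{D_V}\otimes_{D_V}\F_p)$ by $\LL_B$, and $\LL_B$ has weight zero. Frobenius pullback multiplies weights by $p$. So \eqref{rule} and Lemma~\ref{cot} compute $\RHom_\OO(\Omega^1,F^n_*\Omega^j[-j])$ for $j\ge1$. It has
\begin{itemize}
\item one class in degree $2j-1$ if $j=p^m$ with $m\ge n$,
\item one class in degree $2j$ if $j=p^m$ with $m>n$,
\end{itemize}
and no other classes. On $\mathrm B\mu_p$, these classes send $c$ and $\sigma$, respectively, to nonzero multiples of $c^j$. Indeed, we obtain classes with these values by composing the identity, or the maps of Lemma~\ref{ops}, with the $n$th Frobenius of the animated ring $\Sym(\Omega^1[1])$.

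Let $K=F^{n+1}_*\Omega^\bullet$, whose cohomology presheaves are the $F^n_*\Omega^j$. Its stupid and canonical truncations give a cofiber sequence
$$K^{\ge1}\xrightarrow{\ \alpha\ }\tau^{\ge1}K\longrightarrow F^n_*(F_*\OO/\OO).$$
Apply $\RHom_\OO(\Omega^1,-)$. The first term is computed by the list above with $n+1$ in place of $n$, and the second by the list itself. There are no differentials, since classes belonging to different $j$ are never in adjacent degrees.

The map induced by $\alpha$ is injective. Each nonzero class in its source takes a nonzero value on $c$ or $\sigma$, and $\alpha$ is an equivalence on $R\Gamma(\mathrm B\mu_p,-)$ because $R\Gamma(\mathrm B\mu_p,\OO)=\F_p$. Comparing the two lists, the cofiber of $\Xi_n\to\Xi_{n+1}$ has exactly two classes, in degrees $2p^n-1$ and $2p^{n+1}$.

Frobenius is a natural transformation $\mathrm{id}\to F_*$ on $\OO$-modules, and it vanishes on $\Omega^1$. So $\Xi_n\to\Xi_{n+1}$ is zero, and the cofiber is $\Xi_{n+1}\oplus\Xi_n[1]$. It follows that $\Xi_n$ lies in degrees $2p^n$ and $2p^{n+1}+1$, for every $n$. Then $\Xi_{n+1}$ has no class in degree $2p^n-1$, so $\Xi_n$ has one in degree $2p^n$. Likewise $\Xi_{n+1}$ has one in degree $2p^{n+1}$. These two classes exhaust the cofiber.
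\end{proof}

\begin{proof}[Proof of Theorem~\ref{ext}]
We first construct a comparison map. Write $\mathrm B\alpha_p=[\A^1/\mathbb G_a]$, where $a$ acts by $x\mapsto x+a^p$. The form $dx$ is invariant. It gives a map $P(\F_p)\otimes\OO\to P(\Omega^1)$ over $\mathrm B\alpha_p$, natural in $P$. The group $H^{2b}(\mathrm B\alpha_p,\OO)$ is one-dimensional, spanned by $\omega^b$, where $\omega$ is the class of the cocycle $w(x,y)=((x+y)^p-x^p-y^p)/p$. Restricting to $\mathrm B\alpha_p$ and projecting onto this line gives a natural map
$$\eta_P\colon\Xi(P)\to P(\F_p)^\vee[-2b].$$

Let $\delta\in\Ext^2_\OO(\Omega^1,\OO)$ be the class of $\tau^{\le1}F_*\Omega^\bullet$. The coboundary of $x^{p-1}dx$ is $d\,w(x,a^p)$, and the coboundary of $w(x,a^p)$ is $w(a,a')^p$. Hence $\delta(dx)=\pm\omega$. With Proposition~\ref{twist}, this proves the theorem for $b=1$.

Assume that $\eta$ is an equivalence in degrees below $b$. By the K\"unneth formula, it is an equivalence for every tensor product $\Gamma^{b_1}\otimes\dots\otimes\Gamma^{b_r}$ of divided powers with $r\ge2$, all $b_i>0$ and $\sum b_i=b$. Call these functors \emph{decomposable}. The divided power products corepresent weight spaces \cite{FS}. So a simple functor of degree $b$ is either a quotient of a decomposable one, or is additive, in which case it is $I^{(n)}$ with $b=p^n$.

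We claim that every $\Xi(P)$ with $P$ of degree $b$ lies in degrees $\ge2b$. They all lie in degrees $\ge0$. Suppose they all lie in degrees $\ge e$, where $e<2b$. Then $H^e\Xi$ takes surjections to injections. It vanishes on decomposable functors and on $I^{(n)}$. So it vanishes on all simple functors, and hence on all functors. This proves the claim, and shows that $H^{2b}\Xi$ is left exact.

Next suppose that $b=p^n$. There is an exact sequence
$$\textstyle\bigoplus_{0<a<b}\Gamma^a\otimes\Gamma^{b-a}\to\Gamma^b\to I^{(n)}\to0.$$
Let $z\in H^{2b}\Xi(\Gamma^b)$ be the restriction of $\delta^{\otimes b}$, so that $\eta(z)\ne0$. Its pullback to $\Gamma^a\otimes\Gamma^{b-a}$ is detected by $\eta$, where it equals $\binom ba\eta(z)=0$. So $z$ comes from $I^{(n)}$. Thus $\eta$ is nonzero for $I^{(n)}$, and it is an equivalence by Proposition~\ref{twist}.

Finally, the fiber of $\eta_P$ is an exact functor of $P$ with values in degrees $\ge0$. It vanishes on decomposable functors and on $I^{(n)}$. The induction on $e$ used above shows that it vanishes on all functors.
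\end{proof}

Since $\N^b=\tau^{\le b}F_*\Omega^\bullet$, the theorem gives
\begin{equation}\label{vanish}
\RHom_\OO(\N^b,\OO)=0\qquad(b\ge1).
\end{equation}

\subsection{Maps out of the Nygaard filtration}

\begin{prop}\label{size}
Let $j\ge1$ be prime to $p$. Then $\RHom(\N^a,\Omega^j)=0$ for $a>j$. For $n\ge1$, the complex $\RHom(\cQ_n[2n-1],\Omega^j[j])$ has the same dimension in each degree as the dual of $\Sym^n(\fa)_j$.
\end{prop}

\begin{proof}
For any map $B\to A$ of animated $\F_p$-algebras, the Cartier isomorphism gives
$$\N^*(A)\otimes_{\N^*(B)}B\simeq\textstyle\bigoplus_cL\Omega^c_{A/B}[-c].$$
Filter the graded ring $\N^*(B)$ by degree and take $A=B\otimes D_V$. We get a finite $\A^1$-equivariant filtration of $(\N^a)^V$ with layers
$$\N^b\otimes L\Omega_{D_V}^{a-b}[b-a],\qquad0\le b\le a.$$
Here $\lambda$ acts by the scalar $\lambda^m$ on the weight $m$ part of the second factor. By Lemma~\ref{weights} and \eqref{vanish}, only $b=0$ contributes to weight $j$ in \eqref{adj1}, and it contributes the dual of $L\Omega^a_{D_V}[-a]_j$. This is zero for $a>j$, which gives the first claim by \eqref{rule}.

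By (P4), it also follows that the natural map $\cQ_n(A)\to L\Omega^{<n}_{A/B}=B\otimes L\Omega^{<n}_{D_V}$ induces an isomorphism on the weight $j$ part of $\Ext^*(-,\OO)$. So \eqref{rule} gives
$$\RHom(\cQ_n,\Omega^j[j])\simeq(L\Omega_{C_a}^{<n})_j^\vee.$$

For a graded polynomial ring, contraction with the Euler vector field is a contracting homotopy of the de Rham complex in weight $j$. Let $\mathcal Z^c$ denote the closed $c$-forms of weight $j$. Then $\Omega^c_j=\mathcal Z^c\oplus\mathcal Z^{c+1}$ and $\Omega_j^{<n}\simeq\mathcal Z^n[1-n]$, naturally. These identities extend to $D_V$ by sifted colimits, and to $C_a$ by the cube used for \eqref{rule}. It remains to show that $\mathcal Z^n[n]$, evaluated on $C_a$, has the dimensions of $\Sym^n(\fa)_j$.

Let $z_c$ and $s_c$ be the Poincar\'e series, in a variable $q$, of $\mathcal Z^c[c]$ and $\Sym^c(\fa)_j$. Every monomial of weight $j$ is divisible by $x_0$, so $\Sym^c(\fa)_{j-1}\cong\Sym^{c+1}(\fa)_j$. By Lemma~\ref{cot}, $L\Omega^c_{C_a}[c]=C_a\otimes\Sym^c(\fa)$. Therefore
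$$z_c+q^{-1}z_{c+1}=s_c+q^{-1}s_{c+1}.$$
Since $z_0=s_0=0$, we get $z_n=s_n$.
\end{proof}

\section{The prismatic sphere}\label{secsphere}

\begin{defn}
An object $K\in\MS$ is \emph{Hodge acyclic} if $\iHom(K,H_M)=0$ for every $\bar R$-module $M$. An object $N$ is \emph{Hodge local} if $\iHom(K,N)=0$ for every Hodge acyclic $K$.
\end{defn}

For affine $U$, the K\"unneth formula writes $\iHom(U_+,H_M)$ as a finite sum of shifts and twists of spectra $H_{M'}$. So $K$ is Hodge acyclic as soon as $\map(K,T^wH_M)=0$ for all $w$ and $M$. Theorem~\ref{HM} says that $K_1=\cofib(\Lambda\to E)$ is Hodge acyclic.

\subsection{Proof of Theorem~\ref{HM}}
Let $\cF$ be $\N^a$ or $\cQ_n$. By (P4), it is left Kan extended from polynomial $\Z$-algebras up to $p$-completion. The targets below are killed by $p$, so the completion does not matter. Using the Kan extension property once over $R$ and once over $\F_p$, and then pseudo-coherence, we get
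\begin{equation}\label{reduce}
\map\bigl(\cF,\Omega^j_{-/R}\otimes_RM\bigr)\simeq\RHom(\cF,\Omega^j)\otimes_{\F_p}M.
\end{equation}
The left side is computed on smooth $R$-schemes, and the right side on $\Poly$.

\emph{The ring $\Pri$ is Hodge acyclic.} Each level of $\Eb[u^{-1}]$ is a shift of $\on{colim}_a\N^a$. By Proposition~\ref{size} and \eqref{reduce}, it has no maps to $\Omega^j\otimes M$ when $p\nmid j$. Such $j$ are cofinal, so $\Eb[u^{-1}]$ is Hodge acyclic by Lemma~\ref{tel}. By (P2), so is $\Pri/\varphi(\xi)$. Since $\varphi(\xi)\equiv\xi^p$ modulo $p$, Lemma~\ref{bott} shows that $\Pri[1/\varphi(\xi)]$ is Hodge acyclic as well. Hence so is $\Pri$.

\emph{Surjectivity.} A map from $\Lambda$ to an $H$-module factors through $H\otimes\Lambda$. By Proposition~\ref{factor} it factors through $H$, and hence through $E$. So
\begin{equation}\label{restr}
\pi_{-s}\map(E,T^wH_M)\longrightarrow\pi_{-s}\map(\Lambda,T^wH_M)
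\end{equation}
is surjective. By Lemma~\ref{cells}(iii), its target is $M^r$, where $r$ is the number of Milnor monomials of type $(w,s)$.

\emph{Injectivity.} We may replace $E$ by $\fib(\can\colon E\to\Pri)$, whose levels are $\cQ_n[2n-1]$. Take $n\ge\max(w,1)$ with $p\nmid n+w$. Setting $x_0=1$ identifies the monomial basis of $\Sym^n(\fa)_{n+w}$ with the Milnor monomials of weight $w$. So Proposition~\ref{size} and \eqref{reduce} give
$$\pi_{-s}\map\bigl(\cQ_n[2n-1],(H_M)_{n+w}\bigr)=V_n\otimes_{\bar R}M,$$
where $V_n$ is free of rank $r$. By Lemma~\ref{tel}, the source of \eqref{restr} is computed by these towers.

For $M=\F_p$ there is no $\lim^1$ term, and the limit surjects onto $\F_p^r$. So the transition maps of $V_n\otimes\F_p$ are eventually bijective. As $\bar R$ is local, the same holds for the $V_n$. Thus \eqref{restr} is given, for all $M$, by one surjective $r\times r$ matrix over $\bar R$. It is therefore bijective.\qed

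\subsection{Localizing the unit}

\begin{lem}\label{local}
The spectra $h^F$, $\Eb/p$, $E\otimes J^{\otimes j}$ and $E\otimes\Lambda\otimes J^{\otimes j}$ are Hodge local.
\end{lem}

\begin{proof}
Hodge local objects are closed under limits, extensions and twists. For $h^F$, use Proposition~\ref{orient}(i).

Suppose an $E$-module $N$ is $t$-complete, $N/t$ is $u$-complete, and $N/(t,u)$ is $p$-complete. Then $N$ is Hodge local if $N/(t,u,p)$ is. These completeness conditions hold for $E$ by (P3). Hence $E$ and $\Eb/p$ are Hodge local.

The conditions also hold for the last two modules. By Lemma~\ref{cells}(i), these agree with finite cell modules up to arbitrarily high connectivity, and the operators $t$, $u$ and $p$ have dimension zero. Their reductions modulo $(t,u,p)$ are sums of shifts and twists of $H$, by Lemma~\ref{cells}(iii). By connectivity, these sums are also products.
\end{proof}

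\begin{lem}\label{conv}
Let $N=\lim N^{(m)}$, where $\fib(N^{(j+1)}\to N^{(j)})$ is an $E$-module of connectivity at least $j-c$. Then $\fib(N\to N^{(m)})$ has connectivity at least $m-c$, and so does its tensor product with $\Lambda$. In particular $\Lambda\otimes N\simeq\lim\Lambda\otimes N^{(m)}$.
\end{lem}

\begin{proof}
The first claim is clear. Tensoring with an effective pure object commutes with limits and does not lower the connectivity of an $E$-module. So the bound persists after tensoring with such an object, and hence with $\MGL$. Finally, $\Lambda$ is built from modules $\Sigma^sT^w\MGL$ with $s,w\ge0$.
\end{proof}

\begin{thm}\label{SN}
There is a Hodge local $E_\infty$-ring $\SN$ whose unit has Hodge acyclic cofiber. It admits a unique $E_\infty$-map to every Hodge local $E_\infty$-ring. Moreover
$$\SN\otimes\Lambda\simeq E,\qquad\conn(\SN\otimes J^{\otimes m})\ge m,\qquad\pi_{2n}\SN_n(R)\cong\pi_{2n}E_n(R).$$
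\end{thm}

\begin{proof}
Let $L$ be the localization of $\MS$ that kills the localizing tensor ideal generated by $K_1$. By Theorem~\ref{HM}, Hodge local objects are $L$-local. Lemma~\ref{local} then gives $L(\Lambda\otimes J^{\otimes j})=E\otimes J^{\otimes j}$. Define
$$\SN=\lim_mL\Lambda^{(m)}.$$
This is Hodge local, and Lemma~\ref{conv} applies to the tower with $c=0$.

Both $\Lambda\otimes L\Lambda^{(m)}$ and $E\otimes\Lambda^{(m)}$ are finite extensions of modules $E\otimes\Lambda\otimes J^{\otimes j}$, so they are $L$-local. Both receive an $L$-equivalence from $\Lambda\otimes\Lambda^{(m)}$. Hence they agree, compatibly in $m$. Passing to the limit gives
$$\Lambda\otimes\SN\simeq\lim_mE\otimes\Lambda^{(m)}\simeq E$$
under $\Lambda$.

Let $K_2=\cofib(\one\to\SN)$, so that $\Lambda\otimes K_2\simeq K_1$. The unital map $\Lambda\to H$ makes $H_M$ a retract of $\iHom(\Lambda,H_M)$. So $K_2$ is Hodge acyclic. Thus $\SN$ is the localization of the unit with respect to the tensor ideal generated by $K_2$. This gives the $E_\infty$-structure and the universal property.

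The $\SN$-linear map $\SN\otimes\Lambda\to E$ is a map of Hodge local objects with Hodge acyclic cofiber, so it is an equivalence. It follows that $L\Lambda^{(m)}=\SN\otimes\Lambda^{(m)}$, and Lemma~\ref{conv} gives the connectivity bound. Finally, $(E\otimes J^{\otimes j})_n(R)$ is $(2n+j)$-connective by (P1). So only the layer $j=0$ contributes to $\pi_{2n}\SN_n(R)$.
\end{proof}

In particular $u$, $t$ and the elements of $A_{\inf}$ lift uniquely to $\SN$. We put $\SD=\SN[t^{-1}]$ and write $\can\colon\SN\to\SD$ for the localization map. Then $\SD\otimes\Lambda\simeq\Pri$.

\section{Lifting the Frobenius}\label{frob}

The ring $\Pri$ is Hodge acyclic, so the universal property of $\SN$ does not produce a Frobenius. We replace Hodge cohomology by Hodge--Tate cohomology,
$$\HT=\Eb[u^{-1}]/p\simeq\Pri/(p,\varphi(\xi)).$$

\begin{prop}\label{HT}
Let $K_3=\cofib(\one\to\SN[u^{-1}])$. Then $\iHom(K_3,\HT)=0$.
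\end{prop}

\begin{proof}
For an $\SN$-module $N$, consider the forgetful map
$$\gamma_N\colon\iHom_{\SN}(N,\HT)\to\iHom(N,\HT).$$
Write $\HT=\on{colim}_r\HT^r$, where $\HT^r=\Sigma^{-2r}T^r\Eb/p$. Each $\HT^r$ is Hodge local, and $\SN$ is the localized unit. So the analogue of $\gamma_N$ with target $\HT^r$ is an equivalence for every $N$.

We claim that for $N=\Eb$, both sides commute with the colimit over $r$. By (P3), the $n$th level of $\HT/\HT^r$ lies in homotopy degrees $<n-r$, while $\Eb_n$ is $n$-connective on affines. By Lemma~\ref{tel}, the $w$th level of $\iHom(\Eb,\HT/\HT^r)$ lies in degrees $<w-r$. The same bound holds for $\iHom(\Lambda,\HT/\HT^r)$, by Lemma~\ref{cells}(i). Since $\Eb=(\SN\otimes\Lambda)/t$, this proves the claim. Thus $\gamma_{\Eb}$ is an equivalence.

It follows that $\gamma_N$ is an equivalence for $N=E[u^{-1}]/t^m$, and for the colimit of these modules over $m$. For $N=E[u^{-1},t^{-1}]=\Pri[1/\xi]$, both sides vanish. The source vanishes because $t=0$ in $\HT$, and the target vanishes by Lemma~\ref{bott}. So $\gamma_N$ is an equivalence for $N=E[u^{-1}]$.

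For this $N$, the source of $\gamma_N$ is $\iHom(\Lambda,\HT)$, and $\gamma_N$ is a section of restriction along $\Lambda\to E[u^{-1}]$. Hence $\iHom(\Lambda\otimes K_3,\HT)=0$. We conclude because $\HT$ is a retract of $\iHom(\Lambda,\HT)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sphere}]
It remains to construct $\varphi$. Consider the localization that kills the tensor ideal generated by $K_3$. It inverts $\one\to\SN[u^{-1}]$. So $\SN[u^{-1}]$ has a unique $E_\infty$-map to every local $E_\infty$-ring.

As in Lemma~\ref{local}, the module $\Pri\otimes J^{\otimes j}$ is $(p,\varphi(\xi))$-complete, and its reduction is a product of shifts and twists of $\HT$. So it is local, by Proposition~\ref{HT}. By the connectivity bound in Theorem~\ref{SN}, $\SD$ is the limit of a tower with these layers. So $\SD$ is local too, and we obtain a unique map $\varphi\colon\SN[u^{-1}]\to\SD$. Uniqueness of the map to $\Pri$ shows that it lifts the Frobenius of $E$.
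\end{proof}

We now have a map of diagrams of $E_\infty$-rings
\begin{equation}\label{diag}
(\can,\varphi\colon\SN\rightrightarrows\SD)\longrightarrow(\can,\varphi\colon E\rightrightarrows\Pri).
\end{equation}
The map $\Lambda\to Z$ identifies the second diagram with the tensor product of $\Lambda$ and the first. In particular, both squares in \eqref{diag} are pushouts.

\section{Spectral $F$-gauges}\label{gauges}

Let $\cP\subset\MS$ be the localizing subcategory generated by the pure objects. It is closed under tensor products and contains $\Lambda$. The right adjoint $\Gamma\colon\MS\to\cP$ of the inclusion is lax monoidal and preserves colimits. As $\cP$ is generated by dualizable objects, $\Gamma$ is $\cP$-linear.

\begin{lem}\label{graded}
If $A$ is the oriented ring defined by a graded algebra $A_*$, then $\Gamma A$-modules in $\cP$ are equivalent, symmetric monoidally and naturally in $A_*$, to graded $A_*(R)$-modules.
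\end{lem}

\begin{proof}
The symmetric monoidal functor of Section~\ref{basic} sends a pure object to a finite sum of twists of $A_*$. So it restricts to a functor from $\cP$ to graded $A_*(R)$-modules. The right adjoint of this restriction is conservative, preserves colimits, satisfies the projection formula, and sends the unit to $\Gamma A$. Apply the Barr--Beck theorem.
\end{proof}

\begin{const}
For an $E_\infty$-ring $A\in\MS$ and a smooth $R$-algebra $S$, put
$$A(S)=\Gamma\,\iHom(\Spec(S)_+,A)\in\on{CAlg}(\cP).$$
Extend this to all animated $R$-algebras by left Kan extension. The colimits involved are sifted, so they are computed in $\cP$. The construction commutes with tensoring by objects of $\cP$. Hence
$$\Lambda\otimes\SN(S)\simeq E(S),\qquad\Lambda\otimes\SD(S)\simeq\Pri(S).$$

For $A=\SN$ or $\SD$, let $\cMod(A(S))$ be the Bousfield localization of the $A(S)$-modules in $\cP$ that kills the modules $N$ with $\Lambda\otimes N/(p,\xi)=0$. Base change along $\can$ and $\varphi$ preserves these modules, because $\varphi(\xi)\equiv\xi^p$ modulo $p$.
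\end{const}

\begin{defn}
For a quasiregular semiperfectoid $R$-algebra $S$, let $\SH(S)$ be the equalizer of the symmetric monoidal functors
$$\can^*,\varphi^*\colon\cMod(\SN(S))\rightrightarrows\cMod(\SD(S)).$$
For quasisyntomic $S$, let $\SH(S)=\lim\SH(S')$. The limit is over the quasiregular semiperfectoid $S$-algebras $S'$, with the usual bound on cardinality.
\end{defn}

There is a symmetric monoidal functor $\iota\colon\cP\to\SH(S)$ given by free modules. By \eqref{diag}, the rings $E(S')$ define a commutative algebra $\Zs$, whose underlying object is $\iota\Lambda$.

\begin{proof}[Proof of Theorem~\ref{main}{\rm(i)} and {\rm(ii)}]
Conservativity of $\Zs\otimes-$ holds by the definition of the localization.

\emph{Modules.} Forming modules commutes with limits of categories, and $F$-gauges satisfy quasisyntomic descent. So we may assume that $S$ is quasiregular semiperfectoid. The $\Zs$-modules are then the equalizer of the two functors from $(p,\xi)$-complete $E(S)$-modules to $(p,\xi)$-complete $\Pri(S)$-modules.

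Apply Lemma~\ref{graded} and remove the shifts $[2n]$, which is a symmetric monoidal operation on graded $\Z$-modules \cite{Rak}. Derived prismatic cohomology and its Nygaard filtration are completed left Kan extensions. So the two rings become
$$\textstyle\bigoplus_n\N^{\ge n}\Pri_S\{n\}\qquad\text{and}\qquad\bigoplus_n\Pri_S\{n\}.$$
Their complete graded modules are $D(S^{\N})$ and $D(S^{\Pri})$, and the equalizer of $\can^*$ and $\varphi^*$ is $D(S^{\mathrm{syn}})$ \cite[Sections 5.5 and 6.1]{Bha}.

\emph{The functor $\cH$.} For $S$ quasiregular semiperfectoid and $X=\Spec A$ smooth over $S$, let $\cH(X)$ be given by $\SN(A)$ with the maps
$$\can^*\SN(A)\longrightarrow\SD(A)\longleftarrow\varphi^*\SN(A).$$
These are equivalences, since by (P2) they become so after tensoring with $\Lambda$ and completing. In the same way, the known properties of Nygaard-filtered prismatic cohomology \cite{BL,Bha} show that $\cH$ satisfies base change in $S$, the K\"unneth formula, Nisnevich descent and smooth blowup excision.

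So $\cH$ extends to finitely presented smooth schemes over any quasisyntomic $S$, and $\Zs\otimes\cH(X)$ is the $F$-gauge of $X$. By base change from $R$, its reduced value on $\PP^1$ is the invertible object $\iota T^{-1}$. The universal property of $\MS_S$ now extends $\cH$ to compact motivic spectra.

\emph{The dual Steenrod algebra.} Apply Lemma~\ref{cells}(iii) to $Z/p$, and extend scalars along the algebra map $\iota\Gamma(Z/p)\to\Zs/p$. Since $\Zs\otimes\iota T=\Zs\{1\}[2]$, this gives (ii).
\end{proof}

\section{Realizations}\label{real}

\subsection{The Hodge realizations}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(iii)}]
Let $F$ be the formal group law of $\G$, and let $F_\lambda$ be its deformation over $k[\lambda]$. By Lemma~\ref{local} and Theorem~\ref{SN}, there is a unique $E_\infty$-map $\SN\to h^{F_\lambda}$. By Lemma~\ref{graded}, modules over $\Gamma h^{F_\lambda}$ are graded $k[\lambda]$-modules, that is, filtered $k$-modules. Left Kan extension gives natural ring maps
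$$\SN(A)\to\HH^{F_\lambda}_*(A\otimes_Rk)\to\HH^{F_\lambda}_*(A\otimes_Sk)$$
for $S$-algebras $A$. For $A=S$ the target is $k[\lambda]$.

Let $\rho_{\G}$ be extension of scalars along $\SN(S)\to k[\lambda]$, followed by $\lambda$-completion. By uniqueness, the reduction $\SN(S)\to k$ factors through $E(S)$, and it kills $p$ and $\xi$. Hence $\rho_{\G}$ kills every module $N$ with $\Lambda\otimes N/(p,\xi)=0$. So it is a symmetric monoidal functor on $\SH(S)$.

For $A$ smooth over $S$, we get a map $\rho_{\G}\cH(\Spec A)\to\HH_*^{F_\lambda}(A\otimes_Sk)$ of complete filtered modules. Modulo $\lambda$ it is
$$E(A)\otimes_{E(S)}k\longrightarrow\textstyle\bigoplus_n\Omega^n_{A_k/k}[n].$$
This is an equivalence. Indeed, by (P3), $E(-)/(t,u,p)$ is derived Hodge cohomology over $\bar R$, which preserves pushouts. The statement for general $X$ follows by descent.
\end{proof}

\subsection{The \'etale realization}\label{etale}
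Write $\OO=\OO_{\C_p}$, and let $S$ be a smooth or a perfectoid $\OO$-algebra. Let $\SD(S)^\wedge$ be the localization of $\SD(S)$ used to define $\cMod$.

The prismatic cohomology of $S$ is bounded below. So the proof of Lemma~\ref{conv} applies in $\cP$ to the tower of $(p,\xi)$-completions of $\SD(S)\otimes\Lambda^{(m)}$, whose layers are $\Pri(S)^\wedge_{(p,\xi)}\otimes J^{\otimes j}$. The limit of this tower is local, and its tensor product with $\Lambda$ is $\Pri(S)^\wedge_{(p,\xi)}$. So the limit is $\SD(S)^\wedge$. Define the $E_\infty$-ring
$$Q(S)=\map(\one,\SD(S)^\wedge)[1/\xi]^\wedge_p.$$
Lemma~\ref{cells}(iii) gives the following description, naturally in $S$.
\begin{equation}\label{tower}
\begin{gathered}
Q(S)/p\text{ is the limit of a tower whose $j$th layer is a sum of shifts}\\
\Sigma^i(\Pri_S/p)[1/\xi]\text{ with }i\ge j,\text{ finitely many for each }i.
\end{gathered}
\end{equation}

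The same construction applies to $\SN$. The map $\can$ identifies the two results, because it does so on layers. Thus $\varphi\circ\can^{-1}$ is an endomorphism of $Q(S)$. For a smooth proper $\OO$-scheme $X$, we define $Q(X)$ by Zariski descent.

\begin{prop}\label{compare}
There is a natural Frobenius-equivariant equivalence of $E_\infty$-algebras $Q(X)\simeq C^*(X(\C);Q(\OO))$.
\end{prop}

\begin{proof}
We use the pro-\'etale site of the adic generic fiber $X_\eta$, in the sense of \cite{Sch}. Its topos is replete, so hypersheaves are Postnikov complete \cite{MR}. Put $Q(\on{Spa}(B,B^+))=Q(B^+)$ on affinoid perfectoids. There $(\Pri_{B^+}/p)[1/\xi]=B^\flat$. So by \eqref{tower}, $Q$ is a $p$-complete hypersheaf of $E_\infty$-rings.

Functoriality gives a map $Q(X)\to R\Gamma(X_\eta,Q)$. On the layers of \eqref{tower}, it is
$$R\Gamma(X,\Pri/p)[1/\xi]\to R\Gamma(X_\eta,\widehat\OO^\flat).$$
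This is an equivalence by the comparison with $A\Omega$ \cite[Theorem 9.6]{BMS2}, since $L\eta_\mu$ has no effect after inverting $\mu$.

By Postnikov completeness and Artin's comparison theorem, the cohomology of the $p$-completed constant sheaf $\Sph$ is $C^*(X(\C);\Sph_p)$. So the unit of $Q$ gives a map
$$C^*(X(\C);Q(\OO))\to R\Gamma(X_\eta,Q).$$
On layers it is $C^*(X(\C);\F_p)\otimes\C_p^\flat\to R\Gamma(X_\eta,\widehat\OO^\flat)$. This is an equivalence by the primitive comparison theorem \cite[Theorem 5.7]{BMS1}. Both maps commute with Frobenius.
\end{proof}

\begin{prop}\label{witt}
We have $Q(\OO)\simeq\Sph_{W(\C_p^\flat)}$, with its usual Frobenius.
\end{prop}

\begin{proof}
Write $Q_0=Q(\OO)$ and $W=W(\C_p^\flat)$. By the tower, $Q_0$ is connective and $p$-complete, with $\pi_0Q_0=W$.

Let $Y$ be pure. We claim that $Y\otimes\SD(\OO)^\wedge$ is a finite extension of shifts of the unit. Since $t$ identifies $T$ with $\Sigma^2$, its tensor product with $\Lambda$ is a finite sum of even shifts of completed $\Pri(\OO)$. A generator of lowest degree lifts through the tower, because the higher layers are more connected. Coning it off reduces the number of summands. The process ends with a local object killed by $\Lambda$, which is zero.

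It follows that
$$\rho(N)=\map(\one,N\otimes\SD(\OO)^\wedge)[1/\xi]^\wedge_p$$
is a symmetric monoidal, colimit-preserving functor from $\cP$ to $p$-complete $Q_0$-modules. It satisfies $\rho(\Lambda)=W$. Tensor products are $p$-completed in the rest of the proof.

Dualizing Proposition~\ref{compare} gives $\rho(\PP^n_+)\simeq Q_0\otimes\C\PP^n_+$, compatibly with products and with maps of projective spaces. So the motivic orientation makes $\rho(\MGL)$ complex oriented, with the same formal group law. We obtain a map
$$Q_0\otimes\mathrm{MU}\longrightarrow\rho(\MGL)$$
that takes $a_i$ to $a_i$. After base change along $Q_0\to W$, both sides are polynomial on the classes $b_i$ coming from $\C\PP^\infty$, and the map matches these classes. By connectivity it is an equivalence.

Dividing by the $a_i$ gives $Q_0\otimes\Z\simeq\rho(\Lambda)=W$. Thus $Q_0\otimes\F_p$ is the perfect field $\C_p^\flat$. This characterizes the spherical Witt vectors, whose endomorphisms are determined on $\pi_0/p$ \cite[Example 5.2.7]{LurII}.
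\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(iv)}]
Combine Propositions~\ref{compare} and~\ref{witt}. For the last statement, the map $\Sph_p\to Q(\OO)^{\varphi=1}$ is an equivalence. Both sides are $p$-complete and bounded below, so this can be checked after tensoring with $\F_p$. There it is the Artin--Schreier sequence of the algebraically closed field $\C_p^\flat$.
\end{proof}

\end{document}
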